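# The Teichmüller space of an Anosov diffeomorphism beyond dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Anosov diffeomorphism of the 3-torus can be deformed to its linear part through Anosov diffeomorphisms, and that the Anosov diffeomorphisms in each such homotopy class form a space homotopy equivalent to the 3-torus. More generally, the Teichmüller space of a hyperbolic toral automorphism, taken as a homotopy quotient, is weakly contractible when the stable and unstable dimensions are at most three. In particular, no exotic 4-torus carries an Anosov diffeomorphism. In high dimensions the Teichmüller space can have infinitely many components.

## 1. Introduction

Let $L\in GL(d,\mathbb Z)$ be hyperbolic, acting on $\mathbb T=\mathbb R^d/\mathbb Z^d$, with splitting $\mathbb R^d=E^u\oplus E^s$. By Franks and Manning [Fr, Ma], every Anosov diffeomorphism homotopic to $L$ is topologically conjugate to $L$. We study the space of these smooth realizations of $L$. The first question is whether each of them can be deformed to $L$.

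**Previous results.**

* For $d=2$, Cawley [Ca] parametrized the Teichmüller space of $C^{1+\text{Hölder}}$ realizations by pairs of Hölder cohomology classes.
* Using the same Gibbs measures, Farrell and Gogolev [FG2] proved that for $d=2$ the space of Anosov diffeomorphisms homotopic to $L$ is homotopy equivalent to the torus. For $d\ge10$ they found infinitely many components, each containing a smooth conjugate of $L$.
* Gu and Shi [GS] recently extended the two-dimensional results to transitive Anosov flows on 3-manifolds.
* Some high-dimensional exotic tori carry Anosov diffeomorphisms [FJ1, FG1]. Exotic structures have been excluded, also in dimension four, for higher-rank Anosov actions without rank-one factors [FKS].

The deformation theorems above need both invariant bundles to be one-dimensional, because they obtain a coordinate by integrating a measure. To my knowledge, connectedness was not known for any $L$ with $d\geq3$.

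**New results.** For a closed smooth manifold $M$, let $\mathcal A(M,L)$ be the space of pairs $(f,h)$, where $f$ is a $C^\infty$ Anosov diffeomorphism of $M$ and $h:M\to\mathbb T$ is a homeomorphism with $hf=Lh$. We use the $C^\infty$ topology for $f$ and the $C^0$ topology for $h$. These are Cawley's marked Anosov diffeomorphisms.

**Theorem A.** *Suppose $\dim E^u\le3$ and $\dim E^s\le3$. For every $M$, the map*
$$\mathrm{Diff}(M,\mathbb T)\to\mathcal A(M,L),\qquad \phi\mapsto(\phi^{-1}L\phi,\phi),$$
*is a weak homotopy equivalence.*

The hypothesis always holds for $d\le4$. There is no assumption on the spectrum of $L$, and $f$ need not be close to $L$, bunched, or volume preserving.

The Teichmüller space consists of marked Anosov diffeomorphisms modulo smooth conjugacy. Since $\mathrm{Diff}(M,\mathbb T)$ is a single free orbit of $\mathrm{Diff}(M)$, Theorem A says that this space, taken as a homotopy quotient, is weakly contractible.

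**Corollary B.** *Let $d=3$ and $1\le r\le\infty$. The inclusion of the 3-torus of affine maps $x\mapsto Lx+c$ into the space of $C^r$ Anosov diffeomorphisms homotopic to $L$ is a homotopy equivalence. In particular, two Anosov diffeomorphisms of $\mathbb T^3$ are joined by a path of Anosov diffeomorphisms if and only if they are homotopic.*

**Corollary C.** *Let $f$ be an Anosov diffeomorphism of a smooth manifold $M$ homeomorphic to a torus, with stable and unstable dimensions at most three (automatic if $\dim M=4$). Then $M$ is diffeomorphic to the standard torus, and $f$ deforms through Anosov diffeomorphisms to a smooth conjugate of an automorphism.*

Some restriction on dimension is needed even on the standard torus.

**Theorem D.** *Suppose $\dim E^u\ge10$ and $\det(L|E^u)>0$. Then $\mathrm{Diff}(\mathbb T)$ has infinitely many orbits on $\pi_0\mathcal A(\mathbb T,L)$. There are Anosov diffeomorphisms isotopic to $L$ that cannot be joined through Anosov diffeomorphisms to any smooth conjugate of $L$.*

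We do not settle the intermediate dimensions.

**Method.** Section 6 separates the stable and unstable directions. This reduces Theorem A to maps $F$ that preserve the linear unstable foliation and expand its leaves. Section 3 joins $L$ to $F$ through leafwise diffeomorphisms, which need not expand.

The main step, in Section 5, runs this isotopy at different times in different places. Every orbit segment of length $N$ then meets the transition region a bounded number of times, with a bound independent of $N$. Expansion therefore survives. This is impossible at short periodic orbits, which are treated in Section 4 and which produce the obstruction in Theorem D.

The division into long orbits and short closed orbits is in the spirit of Farrell–Jones control theory [FJ2]. The counting is related to small-boundary arguments [Li]. Section 3 follows the pattern of handle straightening [KS], and Section 4 uses sphere surgery as in [H2].

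## 2. Conventions and quoted results

A *family* is a continuous family over a compact polyhedron. Smooth maps carry the $C^\infty$ topology. A family of compactly supported maps has a common compact support. Write $m(B)=\min_{|\xi|=1}|B\xi|$ and $k=\dim E^u$. Fix a Euclidean norm in which $L$ strictly expands $E^u$ and strictly contracts $E^s$.

We use the following results.

**(T1)** [Mo, Mu] In dimension at most three, a homeomorphism of smooth manifolds that is a diffeomorphism near a closed set can be approximated, in the fine $C^0$ topology, by diffeomorphisms agreeing with it near that set.

**(T2)** [Sm, H3, Ce] Let $k\le3$. For every smooth $k$-manifold $V$ without boundary, $\mathrm{Diff}_c(V)\to\mathrm{Homeo}_c(V)$ is a weak equivalence. The group $\mathrm{Diff}_c(\mathbb R^k)$ is weakly contractible, and $\mathrm{Diff}(D^k)\simeq O(k)$. Every smooth $(k-1)$-sphere in $\mathbb R^k$ bounds a smooth ball, and the space of smooth balls with $0$ in their interior is weakly contractible.

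**(T3)** The parametrized isotopy extension theorem, smooth [P1] and topological [EK, Si]. In particular, let $K\subset V$ be closed. Take a family over a disc of embeddings of a neighbourhood of $K$ into $V$. If one member is the inclusion, and all are the inclusion outside a compact subset of $V$, then the family agrees near $K$ with a family in $\mathrm{Homeo}_c(V)$. For smooth embeddings it agrees near $K$ with a family in $\mathrm{Diff}_c(V)$.

**(T4)** [EK, Theorem 5.1] Let $C\subset U\subset\mathbb R^k$, with $C$ compact and $U$ open, and let $\delta>0$. Embeddings $e:U\to\mathbb R^k$ near the inclusion can be deformed, continuously in $e$ and without change outside a fixed compact set, to be the identity on $C$. The inclusion stays fixed. A point stays fixed if $e$ is the identity on its $\delta$-neighbourhood.

**(FM)** [Fr, Ma] Let $g=L+w$ be Anosov, with $w:\mathbb T\to\mathbb R^d$. There is a unique continuous map $h_g=\mathrm{id}+(\text{periodic})$ of $\mathbb R^d$ with $h_gg=Lh_g$. It induces a homeomorphism of $\mathbb T$ and depends continuously on $w$ in the $C^0$ topology.

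**Leafwise expanding maps.** Let $C^1_u$ be the Banach space of continuous maps $v:\mathbb T\to E^u$ with a continuous derivative $\partial_uv$ along $E^u$. The map $F=L+v$ permutes the leaves parallel to $E^u$, with leafwise derivative $D_uF=L|E^u+\partial_uv$. Put
$$\mathcal D=\{v: D_uF\text{ is everywhere invertible}\},$$
$$\mathcal E^u=\{v:\text{for some }N,\ m(D_uF^N)\ge2\text{ everywhere}\}.$$
Both sets are open, so families in them can be mollified. On a compact subset of $\mathcal E^u$ there is a uniform bound $m(D_uF^j)\ge\kappa\lambda^j$ with $\kappa>0$ and $\lambda>1$. For $v\in\mathcal D$, the map $F$ is a proper local diffeomorphism from each leaf to the next, hence a diffeomorphism.

Define $C^1_s$ and $\mathcal E^s$ in the same way, requiring that $D_sF$ be invertible and $\|D_sF^N\|\le1/2$. Inversion identifies $\mathcal E^s$ with the space $\mathcal E^u$ of $L^{-1}$.

## 3. Smoothing along leaves

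In this section $k\le3$. A family of maps between $k$-manifolds is *regular* where its members are $C^\infty$ local diffeomorphisms, with all derivatives jointly continuous in the point and the parameter.

**Lemma 3.1.** *Let $K$ be closed in a smooth $k$-manifold $V$. A family $D^m\to\mathrm{Homeo}_c(V)$ that is regular near $K$ over $\partial D^m$ can be replaced, rel $\partial D^m$, by one that is regular near $K$ over all of $D^m$.*

*Proof.* Work with simplicial sets of families. Let $G\subset\mathrm{Homeo}_c(V)$ consist of those regular near $K$. By (T1) at a vertex and smooth isotopy extension, each simplex of $G$ is a product $\beta\gamma$ with $\beta$ in $\mathrm{Diff}_c(V)$ and $\gamma$ in $\mathrm{Homeo}_c(V\setminus K)$. Thus
$$G=\big(\mathrm{Diff}_c(V)\times\mathrm{Homeo}_c(V\setminus K)\big)/\mathrm{Diff}_c(V\setminus K),$$
a quotient by a free action. By (T2) for $V\setminus K$, the inclusion $\mathrm{Diff}_c(V)\to G$ is a weak equivalence. By (T2) for $V$, so is $G\to\mathrm{Homeo}_c(V)$. ∎

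**Lemma 3.2.** *Let $W=(-1,1)^k$ and $c=[-1,1]^j\times\{0\}$. Let $\Lambda$ be a triangulated cube and $\Lambda_0$ a subcomplex. Let $J_p$, $p\in\Lambda$, be a family of topological embeddings of a neighbourhood of $\overline W$ into $\mathbb R^k$, regular near $(\Lambda\times\partial c)\cup(\Lambda_0\times c)$. Then there is a family $\theta_p$ of homeomorphisms, compactly supported in $(\Lambda\setminus\Lambda_0)\times W$, such that $J_p\theta_p$ is regular near $\Lambda\times c$.*

*Proof.* Enlarge $\Lambda_0$ to a small polyhedral neighbourhood. By (T3), after composing on the left with diffeomorphisms of $\mathbb R^k$, we may assume that $J_p$ is independent of $p$ near $\partial c$.

Put $U_i=(-1,1)^j\times(-r_i,r_i)^{k-j}$, where $r_0<r_1<\dots<r_{\dim\Lambda+2}$ are small. The part of $U_i$ on which $J_p$ depends on $p$ is relatively compact in $U_{i+1}$. We can therefore subdivide $\Lambda$ so that $J_p(U_i)\subset J_q(U_{i+1})$ whenever $p$ and $q$ lie in a common simplex.

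For an $m$-simplex $\sigma$ with barycentre $q$, put $V_\sigma=J_q(U_{m+1})$. Then $J_p(U_0)\subset V_\sigma\subset J_p(W)$ for $p\in\sigma$. Also $V_\sigma\subset V_{\sigma'}$ when $\sigma$ is a face of $\sigma'$.

By induction over the skeleta we construct $\rho_p\in\mathrm{Homeo}_c(V_\sigma)$, $p\in\sigma$, with $\rho_pJ_p$ regular near $c$. Over $\Lambda_0$ take the identity. At any other vertex, apply (T1) on a relatively compact open subset of $U_0$ containing the nonregular points of $c$.

Suppose $\rho$ is defined over $\partial\sigma$. Since $V_\sigma$ is homeomorphic to $\mathbb R^k$, the Alexander trick extends $\rho$ over $\sigma$. Put $e_p=\rho_pJ_p$ and fix $*\in\partial\sigma$. The set $K=e_*(\operatorname{int}c)$ is closed in $V_\sigma$. By (T3), $e_pe_*^{-1}$ agrees near $K$ with a family $\alpha_p\in\mathrm{Homeo}_c(V_\sigma)$. This family is regular near $K$ over $\partial\sigma$. Let $\alpha'_p$ be given by Lemma 3.1, and replace $\rho_p$ by $\alpha'_p\alpha_p^{-1}\rho_p$. This completes the induction.

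Finally set $\theta_p=J_p^{-1}\rho_pJ_p$. ∎

Now let $P$ be a cube and $(f_p,h_p)\in\mathcal A(M,L)$ a family over $P$. Lift $h_p$ to $H_p=(H_p^u,H_p^s):\widetilde M\to E^u\oplus E^s$, and lift $f_p$ so that $H_pf_p=LH_p$. The lifted unstable leaves are the fibres of $H^s_p$. So $P\times M$ has foliation charts
$$(p,z)\mapsto\big((p,H^s_p(z)),\,x(z)\big)\in\Lambda\times\Omega,$$
where $\Lambda$ is a cube, $\Omega\subset\mathbb R^k$ is a box, and $x$ is smooth with $dx$ invertible on the unstable bundle. Unstable leaves depend continuously on $(p,z)$ in the $C^\infty$ topology. Regularity along them is therefore independent of the chart.

**Proposition 3.3.** *Let $J_p=h_p+\xi_p:M\to\mathbb T$ be a family of homeomorphisms, with $\xi_p:M\to E^u$ continuous. Suppose it is regular along unstable leaves for $p$ near $\partial P$. Then there is a family of the same form that equals $J_p$ near $\partial P$ and is regular along unstable leaves everywhere.*

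*Proof.* Cover $P\times M$ by finitely many compact sets $K$, each inside a chart. It suffices to show that if $J$ is regular near a closed set $C$, then it can be made regular near $K$ without change near $C$.

Triangulate $\Lambda$ and take a cubical grid in $\Omega$. Choose both so fine that the union $C'$ of the product cells meeting $C$ lies in the regular set. Consider the grid cells meeting the projection of $K$, together with their faces. For such a cell $c$, let $W_c$ be its open star, and put $\Lambda_c=\{q:\{q\}\times c\subset C'\}$.

Apply Lemma 3.2 to $(c,W_c,\Lambda_c)$, one cell at a time, in order of increasing dimension. The set $(\Lambda\setminus\Lambda_c)\times W_c$ misses $C'$ and the cells already treated, so the hypotheses persist.

After all cells have been treated, use the Alexander trick in each $W_c$ to taper the corresponding $\theta$ to the identity near the frontier of $\Lambda$, away from $K$. The modifications then extend by the identity outside the chart. ∎

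**Corollary 3.4.** *$\mathcal D$ is weakly contractible.*

*Proof.* Take a family $v_p\in\mathcal D$ over $\partial P$, and assume it is smooth on $\mathbb T$. Write $L^{-1}(L+v_p)=\mathrm{id}+w_p$. Its conjugate $\mathrm{id}+L^{-n}w_pL^n$ is a family of leaf-preserving homeomorphisms that tends uniformly to the identity as $n\to\infty$.

For large $n$, apply (T4) successively in finitely many foliation boxes, cutting off the deformation time in the transverse direction. Use boxes whose cores cover $\mathbb T$ with a margin, and take $\delta$ smaller than that margin divided by the number of boxes. This contracts the family to the identity through leaf-preserving homeomorphisms.

Conjugating back, we extend $\mathrm{id}+w_p$ over $P$, and we may take the extension to be regular near $\partial P$. Apply Proposition 3.3 with $(f_p,h_p)=(L,\mathrm{id})$, and compose with $L$. ∎

Call $a:\widetilde M\to E^u$ *equivariant* if $a-H^u_p$ descends to $M$, and similarly for $E^s$.

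**Corollary 3.5.** *Suppose $h_p$ is a family of diffeomorphisms for $p$ near $\partial P$. Then there is a family of smooth equivariant maps $a_p:\widetilde M\to E^u$, equal to $H_p^u$ near $\partial P$, with $da_p$ invertible on the unstable bundle of $f_p$.*

*Proof.* Proposition 3.3 gives such a family $\hat a$, except that it is only smooth along leaves. In a chart, $\hat a=\alpha(p,H^s_p(z),x(z))$, with $\alpha$ and $\partial_x\alpha$ continuous.

Take any smooth equivariant $\sigma:\widetilde M\to E^s$. The smooth maps $\sigma_n=L^n\sigma f_p^{-n}$ converge uniformly to $H^s_p$, and their derivatives along unstable leaves tend uniformly to zero. Mollify $\alpha$, and then substitute $\sigma_n$ for $H_p^s$ with $n$ large. This approximates $\hat a$ and its leafwise derivative locally by smooth maps. Patch the approximations by a partition of unity, using $\hat a$ itself near $\partial P$. ∎

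## 4. The problem at a periodic point

Let $A$ be a linear map of $\mathbb R^k$ with $m(A)>1$. Let $\mathcal S(A)$ be the space of diffeomorphisms $g$ of $\mathbb R^k$ that equal $A$ outside a compact set and satisfy $m(Dg^N)\ge2$ everywhere for some $N$. We show that $\mathcal S(A)$ is weakly contractible for $k\le3$.

A *ball* will mean a smooth closed $k$-ball with $0$ in its interior. Write $D<D'$ if $D\subset\operatorname{int}D'$. Let $\mathcal B$ be the space of balls with $D<AD$. Their boundaries embed in the closed manifold $Q=(\mathbb R^k\setminus0)/A$.

**Lemma 4.1.** *For $k\le3$, the space $\mathcal B$ is weakly contractible.*

*Proof.* For $k=1$ it is a convex set of intervals. Let $k=2$ or $3$.

Write $D\lhd D'$ if $D<D'<AD$. For such a pair,
$$I(D,D')=\{E:D<E<D'\}$$
is an open subset of $\mathcal B$. It is weakly contractible by (T2), because the open shell between $D$ and $D'$ is diffeomorphic to $\mathbb R^k\setminus0$. These sets cover $\mathcal B$, and each finite intersection of them is a union of such sets. By the nerve theorem for such covers [DI, Proposition 4.6], $\mathcal B$ is weakly equivalent to the poset $\mathcal I$ of these sets under inclusion.

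It suffices to show that every order-preserving map $\pi\mapsto I(D_\pi,D'_\pi)$ from a finite poset to $\mathcal I$ is null-homotopic. Recall that pointwise comparable maps of posets are homotopic. After enlarging the sets slightly, the larger ones by more, we have
$$D_\pi\lhd D'_\pi,\qquad\text{and}\qquad D_{\pi_1}\lhd D_\pi,\quad D'_\pi\lhd D'_{\pi_1}\quad\text{for }\pi<\pi_1. \tag{1}$$
List all these balls as $E_1,\dots,E_r$. Replacing one of them by a smaller or larger ball, while keeping (1), does not change the homotopy class. Call this a *move*.

Let $\Sigma_i\subset Q$ be the image of $\partial E_i$. Balls related by $\lhd$ give disjoint $\Sigma_i$. Choose a round ball $B$ centred at $0$ whose boundary has image $S\subset Q$ transverse to every $\Sigma_i$. Put $B_n=A^nB$.

*First we make all $\Sigma_i$ disjoint from $S$.*

For $k=3$, choose a disc $\Delta\subset S$ that is minimal among those bounded by a circle of some $\Sigma_i\cap S$. Its interior misses this $\Sigma_i$. The disc also misses every $\Sigma_j$ disjoint from $\Sigma_i$. Lift $\Delta$ so that its boundary lies on $\partial E_i$. Compress a parallel copy of $\partial E_i$ along $\Delta$, on the side where $\Delta$ lies. Exactly one of the two resulting spheres encloses $0$. It bounds a ball $E^*$.

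For $k=2$, if $\partial E_i$ meets $\partial B_n$, the two circles cut out a bigon in $\mathbb R^2\setminus0$. Choose such a bigon $\Delta$ of least area, over all $i$ and $n$, for an $A$-invariant metric. Any curve $A^l\partial E_j$ disjoint from $\partial E_i$ misses $\Delta$, since otherwise it would cut off a smaller bigon. Push $\partial E_i$ across $\Delta$ to obtain $E^*$.

In both cases $E^*$ contains or is contained in $E_i$, and $\partial E^*$ lies in a small neighbourhood of the connected set $\partial E_i\cup\Delta$. A relation between $E_i$ and $E_j$ says that $\partial E_i$ lies in the shell between two specified consecutive translates of $\partial E_j$. The set $\partial E_i\cup\Delta$ misses those translates, so $E^*$ satisfies the same relation. This is therefore a move. It lowers the total number of components of the sets $\Sigma_i\cap S$, so finitely many moves remove them all.

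*Next we bring all the balls into one shell.*

Now $B_{n(i)}<E_i<B_{n(i)+1}$ for some integers $n(i)$. If these are not all equal, let $n$ be the largest. Take the balls with $n(i)=n$ in an order extending inclusion, smallest first. Replace them one at a time by $E^*=(1-\varepsilon_i)B_n$, with $\varepsilon_i>0$ small and decreasing.

The ball $E^*$ strictly contains all balls of lower level and all balls already moved. It lies strictly inside $E_i$ and the remaining balls. Also $AE^*$ strictly contains every ball. So each replacement is a move.

Repeating this, we make all $n(i)$ equal to one integer $n$. Every $I(D_\pi,D_\pi')$ is then contained in $I((1+\varepsilon)B_n,(1-\varepsilon)B_{n+1})$ for small $\varepsilon$. The map is null-homotopic. ∎

**Proposition 4.2.** *For $k\le3$, every family $g_p\in\mathcal S(A)$ is homotopic in $\mathcal S(A)$ to the constant family $A$.*

*Proof.* **Step 1: arrange $g_p=A$ near $0$.** Since a power of $g_p^{-1}$ is a contraction, $g_p$ has a unique fixed point, continuous in $p$. Move it to $0$ by conjugating with cut-off translations. A $C^1$-small deformation then makes $g_p$ equal to $A_p=Dg_p(0)$ on a ball $|x|\le r_0$.

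By (T2), $g_p$ is homotopic to $A$ through diffeomorphisms. So $A_p$ is homotopic to $A$ in $GL(k,\mathbb R)$. Multiplying by a large scalar in the middle of this homotopy gives a homotopy $A_{p,t}$ from $A_p$ to $A$ through matrices whose eigenvalues all have modulus greater than $1$. We may take it smooth in $t$. Choose $N$ such that $m(A_{p,t}^N)\geq 3$ and $m(Dg_p^N)\ge3$ throughout.

Let $\vartheta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ near $0$ and to $0$ on $[\varepsilon,\infty)$, with $|r\vartheta'(r)|\le\varepsilon$. On $|x|\le r_0$, deform $g_p$ by
$$x\mapsto A_{p,\,t\vartheta(|x|)}\,x .$$
For small $\varepsilon$ this gives proper local diffeomorphisms of $\mathbb R^k$, hence diffeomorphisms.

An orbit segment of length $N$ that meets $\{|x|\le\varepsilon\}$ stays in $\{|x|\le r_0\}$, and $\vartheta$ varies along it by $O(\varepsilon)$. Its derivative is therefore within $O(\varepsilon)$ of some $A_{p,t'}^N$. Other segments are unchanged. So the deformation stays in $\mathcal S(A)$.

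**Step 2: arrange $|g_p(x)|\ge\lambda|x|$ with $\lambda>1$.** The sequence $A^ng_p^{-n}$ is eventually constant on compact sets. Its limit is a family of diffeomorphisms $\psi_p$ of $\mathbb R^k$ with $\psi_pg_p=A\psi_p$.

Choose a round ball $B$ centred at $0$ such that $g_p=A$ outside a compact subset of its interior. Then $\psi_p(B)\in\mathcal B$. The space of embeddings $B\to\mathbb R^k$ with image in $\mathcal B$ fibres over $\mathcal B$, with fibre $\mathrm{Diff}(B)\simeq O(k)$. By Lemma 4.1, there is a homotopy $\psi_{p,t}$ in this space from $\psi_p|B$ to a family of orthogonal maps $O_p$.

Near $\partial B$, this homotopy gives an isotopy of a collared sphere in $Q$. Extend it to an ambient isotopy of $Q$, and lift that to an isotopy $\alpha_{p,t}$ of $\mathbb R^k\setminus0$ commuting with $A$. Extend $\psi_{p,t}$ by $\alpha_{p,t}\psi_p$ outside $B$. We obtain diffeomorphisms of $\mathbb R^k$ with $\psi_{p,t}(Ax)=A\psi_{p,t}(x)$ for $x\notin B$.

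The maps $\psi_{p,t}^{-1}A\psi_{p,t}$ equal $A$ outside $B$ and are smoothly conjugate to $A$. They therefore form a homotopy in $\mathcal S(A)$ starting at $g_p$.

Let $g$ be its endpoint, and let $x\in B$. If $AO_px\in B$, then $g(x)=O_p^{-1}AO_px$. Otherwise $g(x)\notin B$. Thus $|g(x)|>|x|$ for all $x\ne0$. Since $g$ is linear near $0$ and near infinity, compactness gives
$$g(0)=0,\qquad |g(x)|\ge\lambda|x|\ \text{ for all }x,\qquad\text{for some }\lambda>1. \tag{2}$$

**Step 3: contract.** Every diffeomorphism that equals $A$ near infinity and satisfies (2) belongs to $\mathcal S(A)$. Indeed, its derivative expands uniformly near $0$ and near infinity, and each orbit spends a bounded time elsewhere.

By (T2), join $g_p$ to $A$ by diffeomorphisms $g_{p,t}$ equal to $A$ outside a fixed round ball $B'$. After composing with cut-off translations, assume that they fix $0$. Then $|g_{p,t}(x)|\ge\kappa|x|$ for some $\kappa\in(0,1)$.

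Choose a compactly supported radial diffeomorphism $R$ with $|R(x)|\ge|x|$ everywhere and $R(x)=2x/\kappa$ on $AB'$. Put $R_t=(1-t)\mathrm{id}+tR$. The three homotopies $R_tg_p$, $Rg_{p,t}$ and $R_{1-t}A$ all satisfy (2). Together they join $g_p$ to $A$. ∎

## 5. The space of leafwise expanding maps

**Theorem 5.1.** *If $k\le3$, then $\mathcal E^u$ is weakly contractible.*

### A sweep that orbits rarely cross

Put $K=8d+13$. The point of the next lemma is that $K$ does not depend on $N$.

**Lemma 5.2.** *Let $N\ge1$, let $Z$ be the set of periodic points of $L$ of period at most $2N$, and let $U$ be a neighbourhood of $Z$. There are $\delta>0$ and a smooth family $\tau_s:\mathbb T\to[0,1]$, $0\le s\le s_1$, with the following properties.*

1. *$\tau_0$ is supported in $U$, and $\tau_{s_1}\equiv1$.*
2. *For every $s$ and every $\delta$-pseudo-orbit $y_0,\dots,y_{N-1}$ of $L$, the index set splits into at most $K$ intervals. Each is a single index, or an interval on which $\tau_s(y_i)$ is constantly $0$ or constantly $1$.*

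*Proof.* Choose a compact neighbourhood $U'$ of $Z$ with $L^lU'\subset U$ for $0\le l<N$. Choose a smooth function $\beta$ equal to $-1$ on $Z$ and to $1$ outside $U'$.

For $x\notin Z$, the points $L^jx$ with $|j|<N$ are distinct. Trigonometric polynomials of a fixed large degree take arbitrary values at any $d+2$ distinct points. Equality of $d+2$ values imposes $d+1$ independent conditions, while $x$ has only $d$ coordinates. By Sard's theorem, after adding a small such polynomial to $\beta$, no $d+2$ of the values $\beta(L^jx)$, $|j|<N$, coincide for any $x\notin Z$. We still have $\beta<0$ on $Z$ and $\beta>0$ outside $U'$.

There is then $\varepsilon>0$ such that, for all $x\in\mathbb T$ and $s\ge0$,
$$\#\{j:\ |j|<N,\ \ |\beta(L^jx)-s|\le(N+1)\varepsilon\}\le d+1. \tag{3}$$
Otherwise a limit as $\varepsilon\to0$ would give a point $x$ with $d+2$ equal nonnegative values. Such a point cannot lie in $Z$, a contradiction.

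Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Define
$$\tau_s(y)=1-\prod_{l=0}^{N-1}\left(1-\chi\Big(\frac{s-\beta(L^{-l}y)}{\varepsilon}-l\Big)\right).$$
Property 1 holds with $s_1=\max\beta+\varepsilon$.

Choose $\delta$ so that every $\delta$-pseudo-orbit satisfies $|\beta(L^{-l}y_i)-\beta(L^{i-l}y_0)|<\varepsilon$ for $0\le i,l<N$. Put $q_j=(s-\beta(L^jy_0))/\varepsilon$. The product defining $\tau_s(y_i)$ has one factor for each $j$ with $i-N<j\le i$. In that factor, the argument of $\chi$ is within $1$ of $q_j-(i-j)$. There are three cases.

* If $q_j\le-1$, this value of $\chi$ is always $0$.
* If $q_j\ge N+1$, it is $1$ for all $i\in[j,j+N-1]$. The union of these intervals meets $[0,N-1]$ in at most two intervals, an initial one and a final one.
* By (3), there are at most $d+1$ other indices $j$. For each of them, the value is $1$ on an interval of indices $i$, and is $0$ elsewhere with at most three exceptions.

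Apart from at most $3(d+1)$ indices, $\tau_s(y_i)$ is therefore the indicator function of a union of at most $d+3$ intervals. Cutting at the ends of these intervals and on both sides of each exceptional index gives at most $2(d+3)+6(d+1)+1=K$ pieces. ∎

### Perturbations near finitely many periodic orbits

Let $Z\subset\mathbb T$ be finite and $L$-invariant. Let $L$ act diagonally on $Y=Z\times\mathbb R^d$. Consider compactly supported continuous maps $u:Y\to E^u$ whose derivatives of all orders along $E^u$ are continuous. Let $\mathcal M$ consist of those with $m(D_u(L+u)^N)\ge2$ on $Y$ for some $N$.

**Lemma 5.3.** *(a) We have $u\in\mathcal M$ if and only if $D_u(L+u)$ is everywhere invertible and, for each $z\in Z$ of period $\ell$, the return map of $\{z\}\times E^u$ lies in $\mathcal S(L^\ell|E^u)$.*

*(b) If $k\le3$, every family in $\mathcal M$ is homotopic in $\mathcal M$ to $0$.*

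*Proof.* (a) Necessity is clear. Conversely, uniform expansion on $Z\times E^u$ extends by uniform continuity to a region $|x^s|\le\varepsilon$. The map is linear on a region $|x^s|\ge R$. The coordinate $x^s$ evolves by $L$, so an orbit crosses the region in between at most once, in bounded time.

(b) Along an orbit of period $\ell$ in $Z$, the maps of the leaves $\{z\}\times E^u$ form a tuple $(g_1,\dots,g_\ell)$ in $L\cdot\mathrm{Diff}_c(E^u)$. Use the coordinates $(g_1,\dots,g_{\ell-1},\,g_\ell\cdots g_1)$. The only constraint is that the last coordinate lie in $\mathcal S(L^\ell|E^u)$. By (T2) and Proposition 4.2, the restriction of the family to $Z\times E^u$ contracts to $L$.

We have now prescribed the leaf maps, as functions of $(p,t,z,x^s)$, for $x^s=0$. They are also prescribed for $t=0$, and must equal $L$ for $t=1$ and for large $|x^s|$. Since $\mathrm{Diff}_c(E^u)$ is weakly contractible, they extend to all $(p,t,z,x^s)$. By (a), the extension lies in $\mathcal M$. ∎

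Choose $r>0$ so that $(z,x)\mapsto z+x$ embeds $Z\times\{|x|\le r\}$ in $\mathbb T$. If $u$ is supported in the interior of this set, let $\bar u\in C^1_u$ be its transfer to $\mathbb T$. Put $u^\eta(z,x)=\eta\,u(z,x/\eta)$. The maps $L+u^\eta$ and $L+u$ of $Y$ are conjugate by a homothety, so they satisfy the same derivative bounds.

**Lemma 5.4.** *Suppose $m(L^N|E^u)\ge2$. There is $\rho=\rho(N,Z)>0$ such that, if $u$ is supported in $\{|x|\le\rho\}$ and $|u|\le\rho$, then*
$$m(D_u(L+u)^N)\ge2\text{ on }Y\iff m(D_u(L+\bar u)^N)\ge2\text{ on }\mathbb T .$$

*Proof.* For small $\rho$, an orbit segment of length $N$ of either system that meets the support stays in $\{|x|<r\}$, where the two systems coincide. Along every other segment the derivative is $L^N$. ∎

### Proof of Theorem 5.1

Let $v_p$ be a family in $\mathcal E^u$ over a sphere. By Corollary 3.4, there is a homotopy $v_{p,t}\in\mathcal D$ with $v_{p,0}=0$ and $v_{p,1}=v_p$. After mollifying, assume it is smooth in $(t,x)$. Choose $0<\kappa\le1<\lambda$ such that, for all $p,t,j$,
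$$m(D_u(L+v_{p,t}))\ge2\kappa,\qquad m(D_u(L+v_p)^j)\ge\kappa\lambda^j,\qquad m(L^j|E^u)\ge\kappa\lambda^j .$$

Make the following choices in order.

1. Choose $N$ with $\kappa^K\lambda^{N-K}\ge2$.
2. Let $Z$ be the set of points of period at most $2N$, and take $\rho=\rho(N,Z)$.
3. Take $\tau_s$ and $\delta$ from Lemma 5.2, with $U$ the $\rho$-neighbourhood of $Z$.

For a large integer $n$, define
$$G_{p,s}(y)=Ly+L^{-n}v_{p,\tau_s(y)}(L^ny).$$
As $n\to\infty$, these maps converge uniformly to $L$. So for large $n$ they are within $\rho$ of $L$, and their orbits are $\delta$-pseudo-orbits of $L$. On $E^u$ we have
$$L^n\,D_uG_{p,s}(y)\,L^{-n}=L+\partial_uv_{p,t}(L^ny)+\partial_tv_{p,t}(L^ny)\otimes\big(d\tau_s(y)\circ L^{-n}|E^u\big), \tag{4}$$
where $t=\tau_s(y)$. The last term tends uniformly to zero. Fix $n$ so large that, in addition, the conorm of (4) is always at least $\kappa$.

Where $\tau_s$ equals $0$ or $1$, we have $d\tau_s=0$. At such points $G_{p,s}$ agrees to first order with $L$ or with $L^{-n}(L+v_p)L^n$, respectively. So along $j$ consecutive points of an orbit on which $\tau_s$ is constantly $0$ or constantly $1$, the product of the matrices (4) has conorm at least $\kappa\lambda^j$. Lemma 5.2 now gives
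$$m\big(L^n\,D_uG_{p,s}^N\,L^{-n}\big)\ge\kappa^K\lambda^{N-K}\ge2. \tag{5}$$
This is uniform expansion in the norm $|L^n\cdot|$ on $E^u$. Hence $G_{p,s}-L\in\mathcal E^u$ for all $p$ and $s$.

At $s=s_1$ this family is $L^{-n}v_pL^n$. At $s=0$ it has the form $\bar u_p$, with $u_p$ as in Lemma 5.4. The proof of that lemma only compares orbit segments. It therefore applies, with the same $\rho$, when tangent vectors are measured in the norm $|L^n\cdot|$, in which $L^N|E^u$ still has conorm at least $2$. By (5), $u_p\in\mathcal M$, and $\overline{u_p^\eta}\in\mathcal E^u$ for every $\eta\in(0,1]$.

Lemma 5.3(b) gives a homotopy $u_{p,t}$ in $\mathcal M$ from $u_p$ to $0$. By compactness it has a common expansion time $N'$. For sufficiently small $\eta$, Lemma 5.4 with $N'$ shows that $\overline{u_{p,t}^\eta}\in\mathcal E^u$ for all $p,t$.

We have constructed homotopies in $\mathcal E^u$
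$$L^{-n}v_pL^n\ \simeq\ \bar u_p\ \simeq\ \overline{u_p^\eta}\ \simeq\ 0 .$$
The map $v\mapsto L^{-n}vL^n$ is a homeomorphism of $\mathcal E^u$ fixing $0$. So $v_p$ is null-homotopic. ∎

## 6. Separating the two directions

For smooth $v:\mathbb T\to E^u$ and $v':\mathbb T\to E^s$, define
$$\Gamma_n(v,v')(z)=Lz+L^{-n}v(L^nz)+L^nv'(L^{-n}z).$$

**Lemma 6.1.** *Let $\mathcal K\subset\mathcal E^u\times\mathcal E^s$ be compact. There are $\varepsilon>0$ and $n_0$ such that $\Gamma_n(v,v')$ is an Anosov diffeomorphism whenever $n\ge n_0$, the pair $(v,v')$ is within $\varepsilon$ of $\mathcal K$ in $C^1_u\times C^1_s$, and*
$$\|\partial_sv\circ L^{2n}|E^s\|<\varepsilon,\qquad\|\partial_uv'\circ L^{-2n}|E^u\|<\varepsilon. \tag{6}$$

*Proof.* Choose $N$ such that, on $\mathcal K$, the $N$-th leafwise derivatives have conorm at least $4$ on $E^u$ and norm at most $1/4$ on $E^s$. Put $T=(L^n|E^u)\oplus(L^{-n}|E^s)$. Then
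$$T\,D\Gamma_n(z)\,T^{-1}=\begin{pmatrix}L+\partial_uv(L^nz)&\partial_sv(L^nz)\,L^{2n}\\ \partial_uv'(L^{-n}z)\,L^{-2n}&L+\partial_sv'(L^{-n}z)\end{pmatrix}.$$
For small $\varepsilon$ this matrix is invertible. So $\Gamma_n$ is a covering homotopic to $L$, hence a diffeomorphism.

Let $z_j$ be an orbit of $\Gamma_n$. Then $L^nz_j$ is a pseudo-orbit of $L+v$ with error at most $\sup|L^{2n}v'|$. Likewise $L^{-n}z_j$ is a pseudo-orbit of $L+v'$ with error at most $\sup|L^{-2n}v|$. Both errors tend uniformly to zero.

By uniform continuity over $\mathcal K$, for small $\varepsilon$ and large $n_0$ the matrix $T\,D\Gamma_n^N\,T^{-1}$ is everywhere as close as we wish to a block diagonal matrix. The first block of that matrix has conorm at least $4$, and the second has norm at most $1/4$. The cone criterion applies. ∎

### Proof of Theorem A

Let $P$ be a cube, possibly a point. Let $(f_p,h_p)$ be a family in $\mathcal A(M,L)$ whose restriction to $\partial P$ comes from a family in $\mathrm{Diff}(M,\mathbb T)$. We must deform it rel $\partial P$ to such a family over all of $P$. After reparametrizing, assume that $h_p$ is a family of diffeomorphisms near $\partial P$. We drop $p$ from the notation. All estimates are uniform in $p$.

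Apply Corollary 3.5 to $f$ and to $f^{-1}$. It gives smooth equivariant maps $a:\widetilde M\to E^u$ and $b:\widetilde M\to E^s$. The differential $da$ is invertible on the unstable bundle $E^u_f$, and $db$ is invertible on the stable bundle $E^s_f$. Over $\partial P$ we have $(a,b)=H$. Put
$$a_j=L^{-j}af^j,\qquad b_j=L^jbf^{-j},\qquad w=af-La,\qquad w'=bf-Lb.$$
Then $a_j\to H^u$ and $b_j\to H^s$ uniformly. The maps $w$ and $w'$ descend to $M$.

**The unstable part.** The plane field $\ker db$ is complementary to $E^s_f$. Hence $\ker db_j=Df^j(\ker db)$ converges uniformly to $E^u_f$. For large $j$, the map $\Psi_j=(a,b_j)$ therefore induces a local diffeomorphism $M\to\mathbb T$. It is homotopic to $h$, so it is a diffeomorphism.

The uniform limit $\Psi_\infty=(a,H^s)$ is a homeomorphism. Indeed, on each lifted unstable leaf, $a$ is a local diffeomorphism at bounded distance from the homeomorphism $H^u$. It is thus proper, and hence a diffeomorphism onto $E^u$.

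Put $v_j=w\Psi_j^{-1}$ and $v=w\Psi_\infty^{-1}$. Then $\Psi_\infty f\Psi_\infty^{-1}=L+v$, so $v\in\mathcal E^u$. We claim that
$$v_j\to v\ \text{ in }C^1_u,\qquad \|\partial_sv_j\circ L^j|E^s\|\to0. \tag{7}$$

For the first claim, $\Psi_j^{-1}\to\Psi_\infty^{-1}$ uniformly, and
$$\partial_uv_j=dw\circ(da|\ker db_j)^{-1}\longrightarrow dw\circ(da|E^u_f)^{-1}=\partial_uv .$$

For the second, take $\xi\in E^s$ and put $\zeta=D\Psi_j^{-1}(L^j\xi)$. Then $da(\zeta)=0$ and $db(Df^{-j}\zeta)=\xi$. The field $\ker da$ is complementary to $E^u_f$. So $Df^{-j}$ expands it exponentially and carries it towards $E^s_f$, where $db$ is invertible. For large $j$ it follows that $|\zeta|\le C\lambda^{-j}|\xi|$, with $\lambda>1$. Since $\partial_sv_j(L^j\xi)=dw(\zeta)$, this proves (7).

**The stable part.** Symmetrically, $\Psi'_j=(a_j,b)$ is a diffeomorphism for large $j$. The maps $v'_j=w'(\Psi'_j)^{-1}$ converge in $C^1_s$ to some $v'\in\mathcal E^s$, and $\|\partial_uv_j'\circ L^{-j}|E^u\|\to0$.

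**New coordinates.** Put $\Phi_n=(a_n,b_n)$. Then
$$L^n\Phi_n=\Psi_{2n}f^n,\qquad L^{-n}\Phi_n=\Psi'_{2n}f^{-n}.$$
In particular $\Phi_n:M\to\mathbb T$ is a diffeomorphism for large $n$. Also $a_nf-La_n=L^{-n}wf^n$ and $b_nf-Lb_n=L^nw'f^{-n}$. Combining these identities gives
$$\Phi_nf\Phi_n^{-1}=\Gamma_n(v_{2n},v'_{2n}). \tag{8}$$
Over $\partial P$ we have $\Phi_n=h$, and $v_j,v_j',v,v'$ all vanish.

**The deformation.** By Theorem 5.1 for $L$ and for $L^{-1}$, the family $(v,v')$ contracts to $(0,0)$ in $\mathcal E^u\times\mathcal E^s$, rel $\partial P$. Let $\mathcal K$ be the image of this homotopy, and take $\varepsilon$ from Lemma 6.1.

Mollify the homotopy on $\mathbb T$ to obtain smooth pairs $(\tilde v_t,\tilde v'_t)$ within $\varepsilon$ of it. They vanish over $\partial P$ and for $t=1$. Their full derivatives are bounded, so they satisfy (6) for all large $n$.

By (7) and its stable analogue, for large $n$ the pair $(v_{2n},v'_{2n})$ also satisfies (6) and is within $\varepsilon$ of $(v,v')$. Both conditions are convex. They therefore hold along the straight segment from $(v_{2n},v'_{2n})$ to $(\tilde v_0,\tilde v'_0)$.

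Fix such an $n\geq n_0$. Apply $\Gamma_n$ to this segment, followed by $(\tilde v_t,\tilde v'_t)$. By Lemma 6.1 and (8), we obtain a homotopy $g_t$ of Anosov diffeomorphisms from $\Phi_nf\Phi_n^{-1}$ to $L$, constant over $\partial P$.

By uniqueness in (FM), $h_{g_0}=h\Phi_n^{-1}$ and $h_{g_1}=\mathrm{id}$. Hence
$$(\Phi_n^{-1}g_t\Phi_n,\ h_{g_t}\Phi_n)$$
is a homotopy in $\mathcal A(M,L)$, rel $\partial P$, from $(f,h)$ to $(\Phi_n^{-1}L\Phi_n,\Phi_n)$. ∎

## 7. The corollaries

*Proof of Corollary B.* Let $\mathcal X$ be the space of $C^\infty$ Anosov diffeomorphisms homotopic to $L$. Let $\mathcal A_0\subset\mathcal A(\mathbb T,L)$ consist of the pairs with $h$ homotopic to the identity. By (FM), $\mathcal A_0\to\mathcal X$ is a regular covering. Its group is the finite group $\mathrm{Fix}(L)$, acting on $h$ by translation.

The translations of $\mathbb T^3$ include as a weak equivalence into the group of diffeomorphisms homotopic to the identity [Wa, H1, H3]. By Theorem A, the resulting map $\mathbb T^3\to\mathcal A_0$ is a weak equivalence. It is $\mathrm{Fix}(L)$-equivariant, so $\mathbb T^3/\mathrm{Fix}(L)\to\mathcal X$ is a weak equivalence. This is the inclusion of the affine maps.

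The Anosov condition is $C^1$-open, so mollification gives the same conclusion for every $r$. These spaces are metrizable manifolds and have the homotopy type of CW complexes [P2]. The weak equivalences are therefore homotopy equivalences. ∎

*Proof of Corollary C.* A small deformation makes $f$ smooth. It is topologically conjugate to a hyperbolic automorphism $L$, because the Franks–Manning theorem holds for every smooth structure on the torus [Hi]. The conjugacy preserves the stable and unstable dimensions. Now use the surjectivity on $\pi_0$ in Theorem A. ∎

## 8. Proof of Theorem D

Put $A=L|E^u$, so that $Q=(E^u\setminus0)/A\cong S^1\times S^{k-1}$. We use one further result, from pseudo-isotopy theory:

> For $k\ge10$, infinitely many topological isotopy classes of homeomorphisms of $S^1\times S^{k-1}$ contain a diffeomorphism homotopic to the identity.

See [HW] and [HS, Proposition 2.2(A)], which holds in both categories, and the discussion in [FG2, §2].

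**An invariant.** Let $(f,h)\in\mathcal A(\mathbb T,L)$, and let $W$ be the unstable manifold of the fixed point $o=h^{-1}(0)$. Then $h$ induces a homeomorphism from $Q_f=(W\setminus o)/f$ to $Q$.

In a chart of $W$ at $o$, oriented compatibly with $h$, the map $f$ is an orientation-preserving expanding germ. Such germs deform to their linear parts. The orientation-preserving expanding matrices form a space equivalent to $GL^+(k,\mathbb R)$, which is connected with fundamental group $\mathbb Z/2$.

A path of germs from $A$ to $f$ gives a bundle of orbit spaces, and hence an isotopy class of diffeomorphisms $Q\to Q_f$. At most two classes arise. They do not depend on the chart, since oriented charts form a connected space. Composing with $h$ gives a subset $I(f,h)\subset\pi_0\mathrm{Homeo}(Q)$ with at most two elements.

This subset is unchanged by smooth conjugacy. It is constant along paths in $\mathcal A(\mathbb T,L)$, because charts can be chosen continuously along a path. It now suffices to show that the class of every diffeomorphism $\mu$ of $Q$ homotopic to the identity lies in some $I(f,h)$.

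**A local model.** Lift $\mu$ to a diffeomorphism $\tilde\mu$ of $E^u\setminus0$ commuting with $A$. The sphere $\tilde\mu(S^{k-1})$ bounds a smooth ball, by the Schoenflies theorem in dimension $k\geq5$. After composing $\mu$ with $\mathrm{id}\times\sigma$ for a suitable $\sigma\in\mathrm{Diff}^+(S^{k-1})$, the parametrization of this sphere extends over the ball. By the Alexander trick, this does not change the topological isotopy class of $\mu$.

We obtain a diffeomorphism $e$ of $E^u$ equal to the identity near $0$ and to $\tilde\mu$ near infinity. Then $g=eAe^{-1}$ lies in $\mathcal S(A)$.

We may assume that $g$ is isotopic to $A$ with compact support. To see this, represent the inverse of the class of $gA^{-1}$ in $\pi_0\mathrm{Diff}_c(E^u)$ by a map $\gamma$ supported in a small disc far from $0$. Replace $e$ by $\big(\prod_{j\ge0}A^j\gamma A^{-j}\big)e$. This replaces $g$ by $\gamma g$. It changes $\mu$ by a diffeomorphism supported in a disc, which is topologically isotopic to the identity.

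**Inserting the model.** Let $g_t$ be a smooth compactly supported isotopy from $A$ to $g$. Let $\chi$ be a bump function on $E^s$ with $\chi(0)=1$, and put
$$u(x)=g_{\chi(x^s)}(x^u)-Ax^u .$$
Lemmas 5.3(a) and 5.4 hold in every dimension. With $Z=\{0\}$, they show that $f_\eta=L+\overline{u^\eta}$ expands $E^u$ uniformly for small $\eta$. Its derivative on $\mathbb R^d/E^u$ is the contraction induced by $L$, so $f_\eta$ is Anosov. Replacing $\chi$ by $t\chi$ shows that it is isotopic to $L$.

Let $h_\eta$ be its conjugacy to $L$ from (FM). It fixes $0$ and tends uniformly to the identity as $\eta\to0$. Fix a small shell about $0$ in $E^u$ containing several fundamental domains of $A$. For small $\eta$ we have $f_\eta=A$ on this shell, which identifies $Q_{f_\eta}$ with $Q$.

Under this identification, $h_\eta$ induces a homeomorphism close to the identity, hence isotopic to it [EK]. The germ of $f_\eta$ at $0$ along $E^u$ is $A$. The constant path of germs gives the diffeomorphism $Q\to Q_{f_\eta}=Q$ induced by $x\mapsto\eta\tilde\mu(x/\eta)$, which is isotopic to $\mu$. So $[\mu]\in I(f_\eta,h_\eta)$. This proves the first assertion.

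Finally, every homeomorphism commuting with $L$ is affine, by the uniqueness in (FM). So every marking of a smooth conjugate of $L$ is smooth and has invariant $I(L,\mathrm{id})$. Markings continue along paths of Anosov diffeomorphisms. Choosing $[\mu]\notin I(L,\mathrm{id})$ proves the second assertion. ∎
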